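\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\lk}{link}
\DeclareMathOperator{\depth}{depth}
\newcommand{\D}{\Delta}
\newcommand{\G}{\Gamma}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\class}[2]{\left\{\begin{array}{c}\hbox{#1}\\ \hbox{#2}\end{array}\right\}}

\begin{document}
\title{On Kalai's Conjecture for Cohen-Macaulay Flag Complexes}
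\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Kalai's conjecture that every Cohen-Macaulay flag complex has the $f$-vector of a Cohen-Macaulay balanced complex. More generally, for every flag complex we construct a balanced complex with the same $f$-vector, the same Betti numbers and at least the same depth. We also disprove two conjectures of Constantinescu and Varbaro: already in dimension two, the $h$-vector of a vertex decomposable, balanced, flag complex need not be the $f$-vector of a flag complex.
\end{abstract}

\section{Introduction}

No numerical description of the $f$-vectors of flag complexes is known. A theorem of Frohmader \cite{Fr} says that they are $f$-vectors of balanced complexes, and the latter were characterized by Frankl, F\"uredi and Kalai \cite{FFK}. Frohmader's theorem settled the first half of a conjecture of Kalai (see \cite[p.~100]{St}). The second half is the following.

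\begin{conjecture}[Kalai]\label{kalai}
There is an inclusion
\[
\class{$f$-vectors of Cohen-Macaulay,}{flag complexes}\subseteq\class{$f$-vectors of Cohen-Macaulay,}{balanced complexes}.
\]
\end{conjecture}

By a theorem of Bj\"orner, Frankl and Stanley \cite{BFS}, this amounts to saying that the $h$-vector of a $(d-1)$-dimensional Cohen-Macaulay flag complex $\D$ is the $f$-vector of a \emph{$d$-colorable} complex. The main theorem of Constantinescu and Varbaro \cite[Theorem 3.3]{CV} states that $h(\D)$ is the $f$-vector of some simplicial complex when $\D$ is vertex decomposable. Together with Caviglia \cite{CCV}, they later removed this hypothesis by proving the Eisenbud-Green-Harris conjecture for quadratic monomial ideals. A proof of the whole Eisenbud-Green-Harris conjecture in characteristic zero has recently been announced \cite{OAI}. These results do not bound the number of colors by $d$. In particular, the balanced complex of \cite{CCV} has the $h$-vector of $\D$, but in general not its dimension or its $f$-vector. Conjecture \ref{kalai} itself was proved by Browder \cite{Br} for complexes that are suitably close to being balanced.

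Two further conjectures were proposed in \cite[Conjectures 1.4 and 1.5]{CV}. The second implies both the first and Conjecture \ref{kalai}.

\begin{conjecture}[Constantinescu and Varbaro]\label{cv}
Each of the sets
\[
\class{$h$-vectors of vertex decomposable,}{balanced, flag complexes}\quad\hbox{and}\quad\class{$h$-vectors of Cohen-Macaulay,}{flag complexes}
\]
equals the set of $f$-vectors of flag complexes.
\end{conjecture}

Both sets contain the $f$-vectors of flag complexes \cite{CV,CN}, so the question is the reverse inclusion. See \cite[Section 3]{Zh} for a survey. In this paper we show that Conjecture \ref{kalai} is true and that both parts of Conjecture \ref{cv} are false.

Section 2 fixes the notation and recalls a Macaulay-type theorem for colored monomials. In Section 3 we bound the Hilbert functions of quotients of the Stanley-Reisner ring of a flag complex (Theorem \ref{hilbert}), and deduce Kalai's conjecture (Corollary \ref{kalaitrue}). The proof carries Frohmader's induction over from graphs to graded algebras.

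In Section 4 we drop the Cohen-Macaulay hypothesis and obtain our main result.

\begin{thm}\label{main}
Let $\D$ be a flag complex and $K$ a field. There is a balanced complex $\G$ such that
\[
f(\G)=f(\D),\qquad \depth K[\G]\ge\depth K[\D],\qquad \widetilde H_i(\G;K)\cong\widetilde H_i(\D;K)\ \hbox{ for all } i.
\]
If $\D$ is Cohen-Macaulay over $K$, then $\G$ can be chosen pure and shellable.
\end{thm}

This statement contains both halves of Kalai's conjecture. It also extends a theorem of Chong and Nevo \cite[Theorem 1.1]{ChN}, who found a balanced complex with the same $f$-vector whose top Betti number is at least that of $\D$.

In Section 5 we disprove Conjecture \ref{cv} in the smallest possible dimension (Theorem \ref{counter}). For instance,
\[
(1,17,73,19)\in\class{$h$-vectors of vertex decomposable,}{balanced, flag complexes}\setminus\class{$f$-vectors of}{flag complexes}.
\]
The last section contains an example and a question that we leave open.

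\section{Preliminaries}

Our general references are \cite{BH} and \cite{St}. Let $\D$ be a simplicial complex of dimension $d-1$. We write $f(\D)=(f_{-1},\ldots,f_{d-1})$, where $f_i$ counts the faces of dimension $i$. The Stanley-Reisner ring $K[\D]$ has Hilbert series $(h_0+\cdots+h_dt^d)/(1-t)^d$, and $h(\D)=(h_0,\ldots,h_d)$. We ignore final zeros when comparing vectors. For a set of vertices $F$ we put $x_F=\prod_{v\in F}x_v$.

The complex $\D$ is \emph{flag} if its minimal nonfaces have two elements. It is \emph{$c$-colorable} if its vertices can be colored with $c$ colors so that no edge is monochromatic, and \emph{balanced} if it is $d$-colorable. It is Cohen-Macaulay (CM) if $K[\D]$ is. A pure complex is \emph{vertex decomposable} if it is a simplex, or if it has a \emph{shedding vertex} $v$: one for which $\lk_\D v$ and $\D\setminus v$ are vertex decomposable and no face of $\lk_\D v$ is a facet of $\D\setminus v$.

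Depth and Betti numbers do not change under field extensions, so we assume throughout that $K$ is infinite. We will use three standard facts.
\begin{enumerate}
\item[(F1)] The depth of $K[\D]$ is the largest $r\le d$ such that the $(r-1)$-skeleton of $\D$ is CM \cite[Exercise 5.1.23]{BH}.
\item[(F2)] If $\Sigma$ is CM of dimension $r-1$, then $\widetilde H_i(\Sigma;K)=0$ for $i<r-1$, and $\widetilde H_{r-1}(\Sigma;K)$ has dimension $h_r(\Sigma)$.
\item[(F3)] Order the facets of a pure complex $\Sigma$. Suppose that each facet $F$ has a subset $\rho(F)$ such that the subsets of $F$ lying in no earlier facet are exactly those containing $\rho(F)$. Then $\Sigma$ is shellable, hence CM over every field, and $h_j(\Sigma)$ counts the facets with $|\rho(F)|=j$.
\end{enumerate}

Fix integers $p,d\ge0$ and consider the variables
\[
y_1<\cdots<y_p<w_1<w_2<\cdots,
\]
where $w_i$ has color $i$ modulo $d$. If $d=0$ there are no variables $w_i$. Let $\M(p,d)$ be the set of monomials that are squarefree in the $w_i$ and involve at most one $w_i$ of each color. Let $\M_k(p,d)$ be its part of degree $k$. When $p\ge1$ we identify $\M(p-1,d)$ with the set of monomials in $\M(p,d)$ not divisible by $y_1$.

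To compare two monomials of the same degree, we write each as a weakly decreasing word in the variables and compare the words lexicographically. This is the \emph{rev-lex order}, and we order sets of integers of the same size in the same way. A \emph{segment} is a finite initial segment of $\M_k(p,d)$. The \emph{shadow} $\Sh U$ of a set $U$ of monomials consists of the monomials $u/x$, where $u\in U$ and $x$ is a variable dividing $u$.

For $p=0$ the next lemma is the theorem of Frankl, F\"uredi and Kalai \cite{FFK}. The general case follows from a result of Mermin and Peeva on polynomial extensions \cite[Theorem 4.1]{MP}. We include the argument for completeness.

\begin{lemma}\label{shadow}
Let $U\subseteq\M_{k+1}(p,d)$ be finite, and let $C$ be the segment of $\M_{k+1}(p,d)$ with $|C|=|U|$. Then $\Sh C$ is a segment and $|\Sh U|\ge|\Sh C|$. If $p\ge1$, then $\Sh C=\{u: y_1u\in C\}$.
\end{lemma}

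\begin{proof}
We use induction on $p$, starting from \cite{FFK}. Let $p\ge1$ and $y=y_1$. Call a set \emph{stable} if it contains $yu$ whenever it contains $xu$ for some variable $x$. Segments are stable. Hence $\Sh C=\{u:yu\in C\}$, and this is a segment.

We first reduce to the case in which $U$ is stable. Fix a variable $x\ne y$. For a monomial $m$ prime to $xy$, put $D=k+1-\deg m$ and $U_m=\{a: mx^ay^{D-a}\in U\}$. Replace every $U_m$ by $\{0,\ldots,|U_m|-1\}$. The new set still lies in $\M_{k+1}(p,d)$. The number of monomials of the form $mx^ay^b$ in $\Sh U$ is at least $\min(|U_m|,D)$, and at least $|U_{mz}|$ for every variable $z\ne x,y$. After the replacement it equals the largest of these numbers. So the shadow does not grow. Each nontrivial replacement increases the total degree in $y$, so finitely many of them make $U$ stable.

Write $U=\bigcup_jy^{k+1-j}U_j$ and $C=\bigcup_jy^{k+1-j}C_j$, with $U_j,C_j\subseteq\M_j(p-1,d)$. Stability gives
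\[
\Sh U_{j+1}\subseteq U_j,\qquad |\Sh U|=|U|-|U_{k+1}|,\qquad |\Sh C|=|C|-|C_{k+1}|.
\]
Suppose that $|U_{k+1}|>|C_{k+1}|$, and let $u$ be the first monomial of $\M_{k+1}(p-1,d)$ outside $C_{k+1}$. All of $C$ precedes $u$, so no element of $C_j$ comes after the product of the $j$ largest factors of $u$. By induction, the $(k+1-j)$-fold shadow of $C_{k+1}\cup\{u\}$ is a segment with at most $|U_j|$ elements. It contains that product, hence it contains $C_j$. Thus $|C_j|\le|U_j|$ for all $j$, with strict inequality for $j=k+1$. This contradicts $|C|=|U|$.
\end{proof}

\begin{definition}
A sequence $(a_0,a_1,\ldots)$ is \emph{$(p,d)$-admissible} if there are segments $O_k\subseteq\M_k(p,d)$ with $|O_k|=a_k$ and $\Sh O_{k+1}\subseteq O_k$ for all $k\ge0$.
\end{definition}

\begin{remark}\label{criterion}
By Lemma \ref{shadow}, a sequence with $a_0\le1$ is $(p,d)$-admissible as soon as, for each $k\geq0$, some $U\subseteq\M_{k+1}(p,d)$ satisfies $|U|=a_{k+1}$ and $|\Sh U|\le a_k$. Note also that a nonzero $(0,d)$-admissible sequence is the $f$-vector of a $d$-colorable complex.
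\end{remark}

\section{$h$-vectors of Cohen-Macaulay Flag Complexes}

Deleting vertices destroys the CM property, which makes this property hard to use in an induction. We therefore prove a statement about all graded quotients, with no assumption on depth. The choice of an extremal vertex and the addition of new vertices of a single color are taken from the proof of Frohmader's theorem \cite[Section 4]{Fr}.

\begin{thm}\label{hilbert}
Let $\D$ be a flag complex of dimension at most $d-1$. Let $R$ be obtained from $K[\D]$ by adjoining finitely many variables of degree one and dividing by an ideal generated by linear forms. If $\dim R\le p$, then the Hilbert function of every graded quotient $B$ of $R$ is $(p,d)$-admissible.
\end{thm}

\begin{proof}
Suppose first that $\D=\{\emptyset\}$, as is the case when $d=0$. Then $R$ is a polynomial ring in at most $p$ variables. So $B$ has a basis of monomials in $y_1,\ldots,y_p$ that is closed under division, and Remark \ref{criterion} applies. We now assume that $\D$ has a vertex and use induction on $d$.

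For a vertex $v$, let $N(v)$ be the set of vertices $u$ with $\{u,v\}\notin\D$, and put
\[
B^v=B/(x_u:u\in N(v)).
\]
Since $\D$ is flag,
\[
K[\D]/(x_u:u\in N(v))=K[\lk_\D v][x_v].
\]
The link is flag of dimension at most $d-2$, and $R/(x_u:u\in N(v))$ has dimension at most $p$. By induction, \emph{every graded quotient of every $B^v$ has a $(p,d-1)$-admissible Hilbert function.}

Fix $k\ge0$ and choose $v$ so that $\dim_KB^v_k$ is as large as possible. Write $N(v)=\{u_1,\ldots,u_m\}$, and consider the ideals $J_i=(x_{u_1},\ldots,x_{u_i})$ of $B$, with $J_0=0$. Then $J_i/J_{i-1}\cong A^i(-1)$, where $A^i=B/(J_{i-1}:x_{u_i})$. Therefore
\begin{equation}\label{filtration}
\dim_KB_j=\dim_KB^v_j+\sum_{i=1}^m\dim_KA^i_{j-1}\qquad\hbox{for all }j.
\end{equation}
We have $x_ux_{u_i}=0$ for $u\in N(u_i)$, so $A^i$ is a quotient of $B^{u_i}$. Hence its Hilbert function is $(p,d-1)$-admissible. Moreover, by the choice of $v$,
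\begin{equation}\label{maximal}
\dim_KA^i_k\le\dim_KB^{u_i}_k\le\dim_KB^v_k.
\end{equation}

In $\M(p,d-1)$ take the following segments: $U_0$ of degree $k+1$ and size $\dim_KB^v_{k+1}$; $Y$ of degree $k$ and size $\dim_KB^v_k$; and, for $1\le i\le m$, $U_i$ of degree $k$ and size $\dim_KA^i_k$. Admissibility gives $\Sh U_0\subseteq Y$ and $|\Sh U_i|\le\dim_KA^i_{k-1}$ for $i\geq1$. By \eqref{maximal}, we also have $U_i\subseteq Y$ for $i\ge1$.

Let $\xi_1,\ldots,\xi_m$ be new variables, all of one new color, and set
\[
U=U_0\cup\bigcup_{i=1}^m\xi_iU_i.
\]
After renaming variables, $U$ is a subset of $\M_{k+1}(p,d)$. Its shadow is contained in $Y\cup\bigcup_{i=1}^m\xi_i\Sh U_i$. So \eqref{filtration} yields $|U|=\dim_KB_{k+1}$ and $|\Sh U|\le\dim_KB_k$. As $k$ was arbitrary, Remark \ref{criterion} completes the proof.
\end{proof}

\begin{corollary}\label{kalaitrue}
If $\D$ is a CM flag complex of dimension $d-1$, then $h(\D)$ is the $f$-vector of a $d$-colorable complex. Consequently, Conjecture \ref{kalai} holds.
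\end{corollary}

\begin{proof}
The quotient of $K[\D]$ by a linear system of parameters has Hilbert function $h(\D)$. Apply Theorem \ref{hilbert} with $p=0$. By \cite[Theorem 1]{BFS}, the $f$-vector of a $d$-colorable complex is the $h$-vector of a CM balanced complex of dimension $d-1$. This complex has the dimension and the $h$-vector of $\D$, hence also its $f$-vector.
\end{proof}

\section{Depth and Homology of Flag Complexes}

This section is devoted to Theorem \ref{main}. Let $\D$ have dimension $d-1\ge0$. In the augmented chain complex of $\D$ over $K$, let $b_k$ be the rank of the boundary map on the faces \emph{with $k$ vertices}, and put $z_k=f_{k-1}-b_k$. Then $b_{d+1}=0$ and
\begin{equation}\label{betti}
\dim_K\widetilde H_{k-1}(\D;K)=z_k-b_{k+1}\ge0.
\end{equation}

We first realize $b_{k+1}$ as a value of a Hilbert function. The lemma is a form of the known relation between homology and linear stresses (compare \cite{Lee,TWW}).

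\begin{lemma}\label{points}
Let $1\le k\le d-1$. Let $\theta_1,\ldots,\theta_k$ be linear forms whose coefficient matrix has all its $k\times k$ minors nonzero. Then $R=K[\D]/(\theta_1,\ldots,\theta_k)$ has dimension $d-k$, and it has a graded quotient $B$ with
\[
\dim_KB_{k+1}=f_k\qquad\hbox{and}\qquad\dim_KB_k=b_{k+1}.
\]
\end{lemma}

\begin{proof}
On the coordinate subspace of a face $F$ the forms cut out a subspace of dimension $\max(|F|-k,0)$, so $\dim R=d-k$. Let $\delta_G$ be the minor with column set $G$, and let $\varepsilon(v,F)=\pm1$ be the coefficient of $F\setminus v$ in the boundary of $F$. For a face $F$ with $k+1$ vertices, let $q_F$ be the point with coordinates $\varepsilon(v,F)\delta_{F\setminus v}$ for $v\in F$ and $0$ for $v\notin F$. By Cramer's rule all the $\theta_i$ vanish at $q_F$. Let $B$ be the quotient of $R$ by the ideal generated by the forms vanishing at all the $q_F$. Then $\dim_KB_j$ is the rank of the map evaluating $R_j$ at these points.

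Among these points, $x_F$ is nonzero only at $q_F$. Hence $\dim_KB_{k+1}=f_k$.

The space $R_k$ is spanned by the $x_G$ with $G\in\D$ and $|G|=k$. Indeed, suppose that a monomial of degree $k$ with support $H$ is divisible by $x_v^2$. Then $|H|<k$, so some combination of the $\theta_i$ expresses $x_v$ through the variables outside $H$. Substituting it for one factor $x_v$ gives a combination of monomials with larger support, and we can repeat. Finally, $x_G(q_F)=0$ if $G\not\subset F$, while for $G=F\setminus v$ we have
\[
x_G(q_F)=\varepsilon(v,F)\,\frac{x_F(q_F)}{\delta_G}.
\]
So, up to scaling rows and columns, evaluation in degree $k$ is given by the boundary matrix. Its rank is $b_{k+1}$.
\end{proof}

We now describe the sets from which $\G$ will be built. Give each positive integer its residue modulo $d$, taken in $[d]=\{1,\ldots,d\}$, as its color. For $0\le k\le d$, let $\T_k$ be the family of $k$-sets of positive integers with distinct colors, in rev-lex order. For $G\in\T_k$ with $k<d$, let $e(G)$ be the least color missing from $G$. This is also the least integer that can be added to $G$ to give a member of $\T_{k+1}$.

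\begin{definition}
An element $v$ of $F\in\T_k$ is \emph{free} if $v=e(F\setminus v)$, that is, if $v\le d$ and every color smaller than $v$ occurs in $F$. We write $\rho(F)$ for the set of elements that are not free, and we call $F$ \emph{tight} if $\rho(F)=F$. For $F\ne\emptyset$ we put $F^-=F\setminus\min F$.
\end{definition}

The bijection $\mu$ below is a colored version of the usual correspondence between sets and monomials. Related bijections appear in \cite{BFS,BN}.

\begin{lemma}\label{bijections}
Let $1\le k\le d$.
\begin{enumerate}
\item The map $F\mapsto F^-$ is an order-preserving bijection from the sets of $\T_k$ that are not tight to the tight sets of $\T_{k-1}$.
\item There is an order-preserving bijection $\mu:\T_k\to\M_k(d-k+1,d)$ such that the exponent of $y_1$ in $\mu(F)$ is the number of free elements of $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. An element of $F$ smaller than a free element is free. So if $F$ is not tight, then $\min F=e(F^-)$. The elements of $F^-$ exceed this missing color, so $F^-$ is tight. Conversely, if $G$ is tight, then all its elements exceed $e(G)$, so $e(G)$ is the minimum of $G\cup\{e(G)\}$, and it is free. The two maps are inverse to each other. They preserve the order, because larger elements are compared first.

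2. Put $W=F\setminus[d]$, and let $c_1<\cdots<c_{d-|W|}$ be the colors missing from $W$. Write $F\cap[d]=\{c_{i_1},\ldots,c_{i_m}\}$ with $i_1<\cdots<i_m$ and $m=k-|W|$. Define
\[
\mu(F)=\prod_{v\in W}w_{v-d}\;\prod_{j=1}^my_{i_j-j+1}.
\]
For fixed $W$, the indices $i_j-j+1$ run through all weakly increasing sequences of length $m$ in $[d-k+1]$. So $\mu$ is a bijection. If two sets have different parts $W$, these parts decide both their order and the order of their images. If they have the same $W$, both orders are decided by the last $j$ at which the $i_j$ differ. Finally, $c_{i_j}$ is free exactly when $i_j=j$.
\end{proof}

\begin{prop}\label{rank}
If $\D$ is flag and $2\le k\le d$, then at most $b_k$ of the first $f_{k-1}$ sets of $\T_k$ are not tight.
\end{prop}

\begin{proof}
The images of these sets under $\mu$ form a segment $C$ of $\M_k(d-k+1,d)$. Apply Theorem \ref{hilbert} to the algebra given by Lemma \ref{points} for $k-1$ linear forms. We obtain $|\Sh C|\le b_k$. By Lemma \ref{shadow}, $|\Sh C|$ is the number of monomials of $C$ divisible by $y_1$. These correspond to the sets that are not tight.
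\end{proof}

We can now prove the main theorem. In low dimensions we follow the shelling construction of \cite{BFS}. In high dimensions we use a colored analogue of the near-cones of Bj\"orner and Kalai \cite{BK}.

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\D\ne\{\emptyset\}$. Let $r=\depth K[\D]$, so that $1\le r\le d$. By (F1), the $(r-1)$-skeleton $\D'$ of $\D$ is CM. Write $h(\D')=(g_0,\ldots,g_r)$. By (F2), $g_r=z_r$.

Let $R$ be the quotient of $K[\D]$ by a regular sequence of $r$ linear forms. The rings $K[\D]$ and $K[\D']$ agree in degrees at most $r$, so $\dim_KR_j=g_j$ for $j\le r$. Since $\dim R=d-r$, Theorem \ref{hilbert} shows that the segments $O_j\subseteq\M_j(d-r,d)$ of size $g_j$, for $0\le j\le r$, form a set $O$ closed under division.

For $F\in\T_r$, let $\nu(F)$ be obtained from $\mu(F)$ by setting $y_1=1$. Then $\nu$ is a bijection from $\T_r$ to the monomials of degree at most $r$ in $\M(d-r,d)$, and $\deg\nu(F)=|\rho(F)|$. Define
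\[
\G_r=\{F\in\T_r:\nu(F)\in O\}.
\]
For $r<k\le d$, let $\G_k$ consist of the first $z_k$ tight sets of $\T_k$ and the first $b_k$ sets of $\T_k$ that are not tight. There are infinitely many sets of each kind, by Lemma \ref{bijections}. Let $\G$ be the complex generated by $\G_r,\ldots,\G_d$, and let $\G'$ be the complex generated by $\G_r$.

\medskip
\emph{Claim 1. If $F\in\G_r$, $F'<F$ in $\T_r$ and $|\rho(F')|\le|\rho(F)|$, then $F'\in\G_r$.}

Let $j=|\rho(F')|$, and let $u$ be the product of the $j$ largest factors of $\mu(F)$. Then $u$ divides $\nu(F)$, so $u\in O_j$. Since $\mu(F')<\mu(F)$, we have $\nu(F')\le u$. Hence $\nu(F')\in O_j$.

\medskip
\emph{Claim 2. The complex $\G'$ is shellable, and $h(\G')=h(\D')$.}

We verify (F3) for the rev-lex order. Let $F\in\G_r$. The free elements of $F$ are the $r-|\rho(F)|$ least colors missing from $\rho(F)$. So $F$ is the first member of $\T_r$ containing $\rho(F)$.

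Now let $v\in\rho(F)$ and $F'=(F\setminus v)\cup\{e(F\setminus v)\}$. Then $F'<F$. Every free element $u$ of $F$ remains free in $F'$. Indeed, if the color of $v$ is smaller than $u$, then it equals $e(F\setminus v)$, so $F$ and $F'$ have the same colors. Otherwise the colors smaller than $u$ are not affected. By Claim 1, $F'\in\G_r$, so $F\setminus v$ lies in an earlier facet. Thus (F3) applies and gives $h_j(\G')=|O_j|=g_j$.

\medskip
\emph{Claim 3. For $r\le k\le d$, the tight sets of $\G_k$ are the first $z_k$ tight sets of $\T_k$. Every set of $\T_k$ that precedes one of them belongs to $\G_k$.}

For $k=r$ this follows from $|O_r|=z_r$ and Claim 1. For $k>r$, Proposition \ref{rank} says that the first $f_{k-1}$ sets of $\T_k$ include at least $z_k$ tight sets and at most $b_k$ others. So a set that precedes a tight set of $\G_k$, and is not tight itself, is among the first $b_k$ such sets.

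\medskip
\emph{Claim 4. Let $r\le k<d$ and $F\in\G_{k+1}$. Then $F^-$ is among the first $b_{k+1}$ tight sets of $\T_k$, and every $k$-subset of $F$ belongs to $\G_k$.}

If $F$ is not tight, the first assertion follows from Lemma \ref{bijections}. If $F$ is tight, then $e(F^-)<\min F$. So $F'=F^-\cup\{e(F^-)\}$ precedes $F$, and it belongs to $\G_{k+1}$ by Claim 3. It is not tight and $(F')^-=F^-$, so we are back in the first case.

By \eqref{betti} we have $b_{k+1}\le z_k$, so $F^-$ is a tight set of $\G_k$. All other $k$-subsets of $F$ precede $F^-$, and Claim 3 gives the second assertion.

\medskip
Claim 4 shows that $\G'$ is the $(r-1)$-skeleton of $\G$, and that $\G_k$ is the set of faces of $\G$ with $k$ vertices for $k\ge r$. Together with Claim 2 and $z_k+b_k=f_{k-1}$, this gives $f(\G)=f(\D)$. In particular $\G$ has dimension $d-1$, so it is balanced. By (F1), its depth is at least $r$. If $r=d$, then $\G=\G'$ is pure and shellable. It remains to compute the homology.

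\medskip
\emph{Claim 5. For $r\le k<d$, the boundary map of $\G$ has rank $b_{k+1}$ on $\G_{k+1}$.}

Call the last set occurring in a nonzero chain its \emph{leading set}. The boundary of $F$ has leading set $F^-$. These sets are distinct for the $b_{k+1}$ members of $\G_{k+1}$ that are not tight, so the rank is at least $b_{k+1}$.

Conversely, the leading set $G$ of a nonzero cycle is tight. Otherwise $\min G=e(G^-)$, so every other set of $\T_k$ containing $G^-$ comes after $G$. Then $G^-$ could not cancel in the boundary of the cycle. By Claim 4, the leading set of any nonzero boundary of a chain on $\G_{k+1}$ is therefore among the first $b_{k+1}$ tight sets. Hence the rank is at most $b_{k+1}$.

\medskip
By Claim 5, $\G$ and $\D$ have the same numbers $b_k$ and $z_k$ for $k>r$. By Claim 2 and (F2), they also have the same $z_r$. So \eqref{betti} shows that their homology groups agree in dimensions at least $r-1$. In lower dimensions both vanish, by (F2) applied to $\G'$ and $\D'$.
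\end{proof}

\section{A Counterexample in Dimension Two}

Conjecture \ref{cv} is true in dimension at most one \cite[Proposition 5.2]{CV}. It fails in dimension two because of a gap in the possible numbers of triangles in a graph with $\lfloor n^2/4\rfloor+1$ edges. Our proof of this gap is a stability argument of the kind used by Lov\'asz and Simonovits \cite{LS}. Its first step is an averaging over neighborhoods, as in \cite{EFPS}.

\begin{lemma}\label{gap}
For $N\ge8$, no graph has $2N+1$ vertices, $N^2+N+1$ edges and exactly $3N-5$ triangles.
\end{lemma}

\begin{proof}
Suppose that such a graph exists, and denote the three numbers by $n$, $m$ and $t$. Let $t_v$ be the number of triangles containing the vertex $v$. The number of edges joining a neighbor of $v$ to a vertex that is not a neighbor of $v$ is $\sum_{u\sim v}\deg u-2t_v$. The sum of these numbers over all $v$ is
\[
\sum_u(\deg u)^2-6t\ge\frac{4m^2}{n}-6t.
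\]
Since $4m-n^2=3$, there is a partition $A\cup B$ of the vertices for which the number $j$ of \emph{inner edges}, those contained in $A$ or in $B$, satisfies
\[
j\le m-\frac{4m^2}{n^2}+\frac{6t}{n}<\frac{33}{4}-\frac{39}{2N+1}<N-2.
\]
The last inequality holds for $N=8$, and its left side grows by less than $1$ when $N$ grows by $1$. Thus $j\le N-3$.

Write $|A|=N+1+\delta$ and $|B|=N-\delta$, where we may assume $\delta\ge0$. A \emph{missing pair} is a nonadjacent pair with one vertex in each part. The number of missing pairs is
\[
q=|A||B|-(m-j)=j-1-\delta(\delta+1).
\]
Each inner edge forms a triangle with at least $|B|-q$ vertices of the opposite part. Hence
\begin{equation}\label{lower}
t\ge j(N-\delta-q)=j(N+1-j+\delta^2).
\end{equation}
If $4\le j\le N-3$, this gives $t\ge4(N-3)>3N-5$. If $j\le2$, then $\delta=0$, and $t\le2(N+1)<3N-5$ because every triangle has exactly one inner edge. So $j=3$. Now \eqref{lower} forces $\delta=0$, and $q=2$.

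Let $i$ be the number of inner edges in $B$. Let $s\le6$ count the pairs formed by an inner edge and a missing pair that meets it. Then $t\ge3N+i-s$, so $s\ge5+i$. In particular $i\le1$, and some missing pair meets all three inner edges.

\emph{Case 1: $i=0$.} The inner edges form a star with center $x\in A$. A missing pair that avoids $x$ meets at most one of them. As $s\ge5$, both missing pairs contain $x$. Then $t=3(N-2)=3N-6$.

\emph{Case 2: $i=1$.} Now $s=6$. So the two inner edges in $A$ share a vertex $x$, and the missing pairs are $\{x,u\}$ and $\{x,u'\}$, where $\{u,u'\}$ is the inner edge in $B$. Then $t=2(N-2)+N=3N-4$.

Both cases contradict $t=3N-5$.
\end{proof}

\begin{thm}\label{counter}
For every $N\ge8$ there is a two-dimensional, vertex decomposable, balanced, flag complex $\D_N$ on $2N+4$ vertices with
\[
h(\D_N)=(1,\;2N+1,\;N^2+N+1,\;3N-5).
\]
This is not the $f$-vector of a flag complex. Hence both parts of Conjecture \ref{cv} fail in every dimension greater than one.
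\end{thm}

\begin{proof}
Let $H$ be the bipartite graph with parts $\{a,b,c\}$ and $\{p_1,\ldots,p_N\}$ in which
\[
a\sim p_1,p_2,p_3,p_4,\qquad b\sim p_1,p_2,p_3,\qquad c\sim p_3,p_4,\ldots,p_N.
\]
It has $N+3$ vertices and $N+5$ edges. The graphs $H$, $H\setminus a$ and $H\setminus b$ are all connected. Add pairwise nonadjacent vertices $s_0,\ldots,s_N$, and join each of them to all vertices of $H$, omitting only the edges $\{s_0,a\}$ and $\{s_1,b\}$. Let $\D_N$ be the clique complex of the resulting graph. It is flag, pure of dimension two, and $3$-colorable.

The link of each $s_i$ is a connected graph, so it is vertex decomposable. For $i<N$, each face of this link lies in a triangle containing $s_N$. Deleting $s_0,\ldots,s_{N-1}$ in turn leaves the cone over $H$ with apex $s_N$, which is vertex decomposable. So these are successive shedding vertices, and $\D_N$ is vertex decomposable.

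Since $a$ and $b$ have degrees $4$ and $3$ in $H$, we find
\begin{align*}
f_0&=2N+4,\\
f_1&=(N+5)+(N+1)(N+3)-2=N^2+5N+6,\\
f_2&=(N+1)(N+5)-7=N^2+6N-2.
\end{align*}
The formulas $h_1=f_0-3$, $h_2=f_1-2f_0+3$ and $h_3=f_2-f_1+f_0-1$ give the stated $h$-vector. By Lemma \ref{gap}, it is not the $f$-vector of a flag complex. Taking cones gives examples with the same $h$-vector in all higher dimensions.
\end{proof}

\begin{remark}
By \cite[Theorem 4.3]{CV}, $h(\D_N)$ is the $f$-vector of a quasi-flag complex in the sense of that paper. So there are quasi-flag complexes whose $f$-vector is not that of a flag complex, a point left open in \cite[Remark 4.4]{CV}.
\end{remark}

\section{Further Examples and Questions}

We first illustrate the construction of Section 4 on a complex that is not CM.

\begin{example}
Let $\D$ be the disjoint union of two full triangles. Then $d=3$, $r=1$, $(b_2,z_2)=(4,2)$ and $(b_3,z_3)=(2,0)$. The set $\G_1$ consists of the vertices $1,\ldots,6$. The set $\G_2$ consists of the tight edges $23,34$ and the edges $12,13,24,15$, while $\G_3=\{123,234\}$. Thus $\G$ has facets $123$, $234$, $15$ and $6$. Like $\D$, it has $f$-vector $(1,6,6,2)$, depth one and two contractible components.
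\end{example}

The number of colors in Corollary \ref{kalaitrue} cannot be lowered when $h_d\ne0$. When $h_d=0$, there is a sharper statement that would have followed from Conjecture \ref{cv} and Frohmader's theorem, and that the complexes $\D_N$ do not contradict.

\begin{question}
Let $\D$ be a CM flag complex, and let $s$ be the largest index with $h_s(\D)\ne0$. Is $h(\D)$ the $f$-vector of an $s$-colorable complex?
\end{question}

The answer is yes for $s=\dim\D+1$ by Corollary \ref{kalaitrue}, and for $s\le2$ by the proof of \cite[Proposition 5.2]{CV}. We do not know it in general. The induction of Theorem \ref{hilbert} does not apply, since passing to a link lowers the dimension but need not lower $s$.

\end{document}
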